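\documentclass{amsart}
\usepackage{amssymb,mathtools,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand\R{\mathbb R}
\newcommand\D{\mathrm d}
\newcommand\M{\mathrm m}
\newcommand\p{\partial}
\newcommand\e{\mathbf e}
\newcommand\ep{\varepsilon}
\newcommand\Rm{\mathsf R}
\newcommand\Q{\mathsf Q}
\newcommand\C{\mathcal C}
\newcommand\G{\mathcal G}
\newcommand\A{\mathcal A}
\newcommand\T{\mathcal T}
\newcommand\PP{\mathcal P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}
\title{Blow-up of wave maps along hyperbolic closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth wave maps from $\R^{1+d}$ into a Riemannian manifold $M$ can blow up in finite time whenever $M$ contains a hyperbolic closed geodesic and $d$ exceeds an absolute constant. Global regularity therefore fails for every closed negatively curved target, and for an open and dense set of metrics on every closed manifold of dimension at least two. As far as we know, this is the first blow-up construction that needs no symmetry of the target. The solution follows the geodesic with a timelike gradient. Its normal part then solves a Klein-Gordon system with spacelike rays, and wave packets on these rays drive the tangential part to a singularity.
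\end{abstract}

\maketitle

\section{Introduction}

We study the formation of singularities for wave maps from Minkowski space $(\R^{1+d},\M)$ into a prescribed Riemannian manifold $(M,g)$ of dimension $\nu\ge2$. Our solutions stay close to maps of the form
\begin{equation}\label{factor}
\R^{1+d}\xrightarrow{\ \psi\ }\R\xrightarrow{\ \gamma\ }M,
\end{equation}
where $\gamma$ is a closed geodesic. We assume that $\gamma$ is \emph{hyperbolic}: its linearized Poincar\'e map has no eigenvalue of modulus one. Equivalently, no nonzero normal Jacobi field along $\gamma$ is bounded. The main result is the following.

\begin{thm}[Rough version]\label{rough}
Suppose that $(M,g)$ contains a hyperbolic closed geodesic, and let $d\ge999$. Then there are smooth initial data, with constant position and zero velocity outside a compact set, for which the wave maps equation $\R^{1+d}\to M$ has no global smooth solution.
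\end{thm}

\begin{cor}\label{cor}
For $d\ge999$, global regularity fails for the following targets and for all of their Riemannian covers:
\begin{enumerate}
\item every closed manifold of negative sectional curvature;
\item every closed orientable surface of genus at least two, with any metric;
\item every closed manifold of dimension at least two, with any metric from a $C^2$-open and dense set of smooth metrics.
\end{enumerate}
\end{cor}

In the first case closed geodesics exist, and all of them are hyperbolic. In the second, the geodesic flow has positive entropy \cite{Di} and hence a hyperbolic periodic orbit \cite{Katok,LS}. In the third, Contreras \cite{Co} proved that the geodesic flow of every metric in such a set has a nontrivial hyperbolic basic set, and a basic set contains periodic orbits. Wave maps lift to covers.

The rest of the introduction reviews earlier work and explains the mechanism. Section \ref{geo} contains the geometric preliminaries, and Section \ref{back} defines a singular background. In Section \ref{approx} we turn it into an approximate solution. Section \ref{lin} inverts the linearized operator, and Section \ref{final} states and proves the precise form of Theorem \ref{rough}.

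\subsection{Background and motivation}
With $\Box=-\p_t^2+\Delta$, the wave maps equation in local coordinates is
\begin{equation}\label{WM}
\Box\phi^i+\Gamma^i_{jk}(\phi)\,\M(\D\phi^j,\D\phi^k)=0;
\end{equation}
see \cite{SS} for the basic theory. When $d=2$, blow-up into a compact target requires a nonconstant harmonic sphere \cite{ST}, so negative curvature excludes it.

For $d\ge3$ the equation is energy supercritical, and what is known about blow-up consists of examples. Shatah \cite{Sh} found self-similar blow-up into the round sphere. Donninger, Sch\"orkhuber and Wittenstein \cite{DSW} treated rotationally symmetric perturbations of it. Negatively curved targets that admit blow-up were built by Cazenave, Shatah and Tahvildar-Zadeh for $d=7$ \cite{CST}, by Donninger and Glogi\'c for $d\ge8$ \cite{DG}, and recently by Wei for $d=6$ \cite{Wei}. These dimensions are much lower than ours, but in those three works the metric is designed for the purpose. For a negatively curved target given in advance, blow-up is listed as a major open problem even in constant curvature \cite{GHL}. All the constructions we know of use rotational symmetry in the target, which a general metric lacks even locally.

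The maps \eqref{factor} with $\Box\psi=0$ solve \eqref{WM} in every target. Sideris \cite{Si} studied their stability for finite energy $\psi$. Abbrescia and Chen \cite{AC} took $\psi$ linear. They observed that in geodesic normal coordinates the tangential perturbation solves a wave equation, while the curvature turns $\M(\D\psi,\D\psi)$ into a mass for the normal perturbation. That observation is our starting point. They used positive masses to prove stability, whereas we exploit the unstable case.

\subsection{Explanation of the result}
Write $\phi=(\psi,u)$ in geodesic normal coordinates. Let $\Rm$ be the curvature matrix along $\gamma$, and suppose that $\Omega^2=-\M(\D\psi,\D\psi)$ is large and positive. Schematically, \eqref{WM} becomes the wave--Klein-Gordon system\footnote{In negative curvature $\Rm<0$, so a timelike gradient gives a negative squared mass, in agreement with the growth of Jacobi fields. Theorem 1.1 of \cite{AC} pairs the signs the other way. We use only the identities for the Christoffel symbols from that paper, which are unaffected.}
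\[
\Box\psi\approx\dv\big(\langle\Rm u,u\rangle\nabla\psi\big),\qquad \Box u-\Omega^2\Rm(\psi)u\approx0 .
\]
Hyperbolicity implies that the second equation has wave packets with \emph{spacelike} rays. Such a ray can dip into a backward light cone and leave it again. Through the first equation, the packet leaves behind a thin incoming pulse in $\psi$, which focuses at the tip of the cone. There it creates a larger $\Omega$ on a smaller scale, and the process repeats. This gives a map that is smooth up to the boundary of the cone, is singular at the tip, and solves \eqref{WM} up to an error vanishing to infinite order at the tip.

The Cauchy problem is of no use in removing the error, because the linearized flow grows exponentially in $\psi$. We use a multiplier tangent to the level sets of $\psi$ instead. It never differentiates $\Rm(\psi)$, and by duality it yields a right inverse with polynomial bounds.

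\begin{rmk}[Sources of the method]
Correcting a very accurate approximate blow-up solution is a familiar strategy \cite{KST,SWZ}. Cascades in which each scale amplifies the next appear in \cite{CM}, and the use of averaged oscillations as a source is basic to convex integration \cite{DS}. We also use Bloch wave asymptotics \cite{BLP}, Whitham's averaged conservation laws \cite{Wh}, Morawetz multipliers \cite{Mo}, and solvability by weighted estimates and duality \cite{Ho}.
\end{rmk}

\begin{rmk}[Dimensionality and scope]
The number $999$ does not depend on $M$, and we have not optimized it. A large dimension makes focusing strong and the packets small, so that crude estimates suffice. We prove nothing about lower dimensions or about stability of the blow-up. Some hypothesis on $M$ is necessary, since flat tori admit no blow-up.
\end{rmk}

\section{Geodesic normal coordinates and the Jacobi operator}\label{geo}

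Let $\gamma$ have unit speed and period $L$, and let $E_1=\dot\gamma,E_2,\dots,E_\nu$ be a parallel orthonormal frame. For a small ball $B\subset\R^{\nu-1}$, the map $(\sigma,w)\mapsto\exp_{\gamma(\sigma)}\sum_{i\ge2}w^iE_i$ is a local diffeomorphism from $\R\times B$ to $M$. We pull back $g$ and construct wave maps into $\R\times B$. Put $\e=(1,0,\dots,0)$ and $\Rm^i_k(\sigma)=g(R(E_k,E_1)E_1,E_i)$. The matrix $\Rm$ is symmetric and $\Rm\e=0$. As in \cite[Sections 2 and 3]{AC},
\begin{equation}\label{fermi}
\begin{gathered}
\Gamma^i_{jk}(\sigma\e)=0,\qquad \p_k\Gamma^i_{11}(\sigma\e)=\Rm^i_k(\sigma),\\
g_{ij}=\delta_{ij}+O(|w|^2),\qquad g_{11}=1-\langle\Rm w,w\rangle+O(|w|^3).
\end{gathered}
\end{equation}
The holonomy of $\gamma$ gives an orthogonal matrix $\mathsf O$ fixing $\e$ such that $y\mapsto L\e+\mathsf Oy$ is an isometry. We call $U:\R\to\mathbb C^\nu$ \emph{periodic} if $U(\sigma+L)=\mathsf OU(\sigma)$, and let $\|U\|^2$ be the mean of $|U|^2$. On periodic functions the operators
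\[
J_\kappa=-(\p_\sigma+i\kappa)^2-\Rm,\qquad\kappa\in\R,
\]
form an analytic self-adjoint family with compact resolvent. Their eigenvalues and orthonormal eigenfunctions can be chosen analytic in $\kappa\in\R$ \cite[Chapter VII, Theorem 3.9]{Kato}.

\begin{lem}\label{bloch}
We have $\ker J_0=\mathbb C\e$. There are an eigenvalue branch $E(\kappa)$ and a number $\kappa_0$ with
\begin{equation}\label{tach}
0<E'(\kappa_0)^2<4E(\kappa_0)
\end{equation}
such that, for each integer $l\ne0$, the kernel of $J_{l\kappa}-l^2E(\kappa)$ has constant dimension in an $l$-dependent neighborhood of $\kappa_0$. There the orthogonal projection $\Pi_l$ onto this kernel is analytic, and
\begin{equation}\label{HF}
\Pi_l(\p_\sigma+il\kappa)\Pi_l=\tfrac{il}2E'(\kappa)\Pi_l.
\end{equation}
\end{lem}

\begin{proof}
A normal element $U$ of $\ker J_\kappa$ gives the bounded Jacobi field $e^{i\kappa\sigma}U$. So zero is never an eigenvalue of the normal part of $J_\kappa$, and $\ker J_0=\mathbb C\e$.

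The least positive eigenvalue of the normal part is therefore continuous and periodic in $\kappa$. It attains a positive minimum at some $\kappa_*$. An analytic branch $E$ through this minimum has $E'(\kappa_*)=0$. It is not constant, because a fixed periodic ODE has only finitely many Floquet multipliers. Thus \eqref{tach} holds in a punctured neighborhood of $\kappa_*$.

For each branch $\tilde E$ and each $l$, the function $\tilde E(l\kappa)-l^2E(\kappa)$ either vanishes identically or has isolated zeros. Choose $\kappa_0$ outside the countable set of all these isolated zeros. Finally, \eqref{HF} follows by differentiating $(J_{l\kappa}-l^2E)\Pi_l=0$ and applying $\Pi_l$.
\end{proof}

\begin{lem}\label{lyap}
There is a smooth symmetric matrix $\Q(\sigma)$, with $\Q$ and $\Q'$ bounded, such that $\frac{\D}{\D\sigma}\langle\Q y,y\rangle\ge|y|^2$ whenever $y=(z,z')$ and $z$ is a normal solution of $z''+\Rm z=0$.
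\end{lem}

\begin{proof}
By hyperbolicity, $y=y_s+y_u$ with solutions $y_s$ and $y_u$ that decay exponentially at $+\infty$ and $-\infty$ respectively. Set
\[
\langle\Q(\sigma)y(\sigma),y(\sigma)\rangle=2\int_{-\infty}^\sigma|y_u|^2-2\int_\sigma^\infty|y_s|^2 .
\]
The derivative is $2|y_u|^2+2|y_s|^2\ge|y|^2$. The bounds follow from periodicity.
\end{proof}

\section{The singular background}\label{back}

Until the last paragraph of the paper, $d=2n+1$ with $n=499$. It matters that $n$ is odd. The variable $t$ is the time \emph{remaining} until blow-up, and
\[
X=(t,x),\qquad x=r\omega,\qquad V=t-r,\qquad \C=\{t>0,\ V\ge0\}.
\]
The measure $\D\omega$ on $\mathbb S^{d-1}$ has mass one. Indices are raised with $\M$, and $\p$ denotes any spacetime derivative. Smoothness on $\C$ includes the boundary $V=0$. We extend functions across this boundary by Seeley's linear extension \cite{Se} in the variable $r/t$, which is bounded in every $C^k$ and commutes with scaling. A function is \emph{flat} if it and all its derivatives are $O(t^m)$ for every $m$.

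\subsection{A self-similar free wave}
Let $\Lambda$ be large; it is fixed in Section \ref{rays}. Choose a smooth $f$ on $(0,\infty)$ with $f(\Lambda s)=\Lambda^{-1/4}f(s)$, such that $f'$ is positive, nonincreasing, and equal to $1$ on $[\Lambda^{-1/2},4]$. Then $f'(s)\le s^{-5/2}$ for $s\le1$. Define
\[
\bar\psi(t,x)=\int f(t-x\cdot\omega)\,\D\omega=\langle f(t+r\mu)\rangle .
\]
Here $\langle\cdot\rangle$ is the mean over $\mu\in[-1,1]$ with weight $(1-\mu^2)^{n-1}$.

This free wave belongs to $C^9(\C)$ and satisfies $\bar\psi(\Lambda X)=\Lambda^{-1/4}\bar\psi(X)$. Since $f'>0$, we have $\bar\psi_t>|\bar\psi_r|$. By self-similarity, $\bar\psi_t$ and $\bar\Omega=(\bar\psi_t^2-\bar\psi_r^2)^{1/2}$ are both comparable to $t^{-5/4}$. The bound on $f'$ and one integration by parts in $\mu$ show that
\begin{equation}\label{almostlinear}
\D\bar\psi\to\D t\quad\text{and}\quad\p^2\bar\psi\to0\qquad\text{on }\{t=r=1\}\text{ as }\Lambda\to\infty .
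\end{equation}

Define $\rho\ge0$ by $\rho^d=d\int_0^r\bar\psi_t(t,s)s^{d-1}\D s$. Then $\rho\approx rt^{\beta-1}$ with $\beta=1-\frac5{4d}$, and the wave equation gives
\[
\rho^{d-1}\D\rho=r^{d-1}(\bar\psi_t\,\D r+\bar\psi_r\,\D t).
\]
Hence the $C^7$ vectorfield $\bar Y=\rho\nabla\rho/\M(\D\rho,\D\rho)$ satisfies $\bar Y\bar\psi=0$ and $|\bar Y|\approx r$.

\begin{lem}\label{convex}
The tensor $\bar\pi=\frac12\bar\Omega^{-2}\mathcal L_{\bar Y}(\bar\Omega^2\M)$ is diagonal in the orthonormal frame along $\nabla\bar\psi$, $\nabla\rho$ and the angular directions. Its first entry is zero. Its second entry is bounded and tends to $1$ as $r/t\to0$. Its angular entries are bounded below by a positive constant.
\end{lem}

\begin{proof}
In the coordinates $(\bar\psi,\rho,\omega)$ we have $\bar Y=\rho\p_\rho$ and
\[
\bar\Omega^2\M=-\D\bar\psi^2+\frac{\bar\Omega^2}{\M(\D\rho,\D\rho)}\D\rho^2+(\bar\Omega r)^2g_{\mathbb S^{d-1}} .
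\]
So $\bar\pi$ is diagonal, with first entry zero and angular entries $\bar Y\log(\bar\Omega r)$. Near the axis $\bar Y=x\cdot\nabla_x+O(r^2/t)$, so all spatial entries equal $1$ on the axis. By self-similarity, it remains to show that $\bar Y(\bar\Omega r)>0$ for $r>0$.

Put $a=\bar\psi_t=\langle f'\rangle$, $b=\bar\psi_r=\langle\mu f'\rangle$ and $P(\mu)=(a\mu-b)(a-b\mu)$. The field $\bar Y$ is a positive multiple of $a\p_r-b\p_t$. Note that $\langle f'\p_\mu P\rangle=a\bar\Omega^2$. Integrating by parts in $\mu$,
\[
\bar\Omega\,(a\p_r-b\p_t)(\bar\Omega r)=r\langle f''P\rangle+a\bar\Omega^2=2(n-1)\big\langle f'\,(a\mu-b)\,k(\mu)\big\rangle,\qquad k(\mu)=\frac{\mu(a-b\mu)}{1-\mu^2}.
\]
Since $\langle f'(a\mu-b)\rangle=0$, we may replace $k(\mu)$ by $k(\mu)-k(b/a)$. The mean is then positive, because $k'=(a-2b\mu+a\mu^2)/(1-\mu^2)^2>0$.
\end{proof}

\subsection{Decomposition into pulses}
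Let $\A G(s)=\int_s^\infty G(s')(s'-s)^{-1/2}\D s'$ be the Abel transform, so that $\A^2G(s)=\pi\int_s^\infty G$. Now fix $G$ to be the $n$-fold primitive, starting from $0$, of $\pi^{-1}\A f'$. Then
\begin{equation}\label{abel}
G>0,\qquad G(\Lambda s)=\Lambda^{n-3/4}G(s),\qquad f=-\A G^{(n)} .
\end{equation}

Fix a small $\ep>0$. In exponents, $C$ denotes a constant depending only on $n$, and we take $\ep$ so small that $C\ep<1/100$. Let $\lambda_1$ be a small integer power of $\Lambda$, and let $\lambda_{j+1}$ be the largest integer power of $\Lambda$ not exceeding $\lambda_j^{1+\ep/100}$. Put
\[
v_j=\lambda_j^{1/16},\qquad h_j=v_j^4,\qquad \eta_j=\lambda_jv_j,\qquad \ell_j=v_j^{1+\ep},\qquad \ell_j'=\ell_jv_j^{\ep/100}.
\]
The $j$-th pulse will be emitted at time $\lambda_j$, with width about $\eta_j$, by a packet of wavelength $\lambda_jh_j$. Note that $\lambda_i\ell_i'\ge\lambda_j\ell_j$ for $i<j$.

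For $j\ge3$ choose $\zeta_j\in C_c^\infty(\eta_{j+2},\eta_{j-2})$ with $|\zeta_j^{(k)}(s)|\lesssim_k s^{-k}$. We require that the sums of $\zeta_j^2$ over even $j$ and over odd $j$ both equal $1$ for small $s>0$. Choose also smooth functions $\chi_j(\omega)$, depending only on the parity of $j$, such that $\chi_0^2+\chi_1^2=1$ and each vanishes near a pair of antipodal points.

The function $G_j(s)=\zeta_j(\lambda_js)^2G(s)$ is supported in $[\ell_j,v_j^{1-\ep}]$. Define smooth free waves $\bar\psi_j$ by
\begin{equation}\label{pulse}
\bar\psi_j(\lambda_jX)=-h_j^{-1}\int\chi_j(\omega)^2\,\big(\A G_j^{(n)}\big)(t-x\cdot\omega)\,\D\omega .
\end{equation}
By \eqref{abel} and scaling, $\bar\psi=\psi_{\rm in}+\sum_j\bar\psi_j$ in the interior of $\C$. The remainder $\psi_{\rm in}$ comes from the part of $G$ supported away from $0$, so it is a smooth free wave on $\R^{1+d}$.

For $X\in\C$, the integrand in \eqref{pulse} is supported on a set of measure $O(\min(1,(v_j^{1-\ep}/t)^n))$. Consequently $\psi_j=\bar\psi_j$ satisfies
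\begin{equation}\label{H1}
|\p^k\psi_j|\le C_k\,v_j^{-3/4}\eta_j^{-1/4}(\lambda_j\ell_j')^{-k}(1+t/\eta_j)^{-n}\qquad\text{on }\C,\quad k\ge0,
\end{equation}
with constants independent of $j$.

\subsection{Sources near the light cone}
Let $\G F$ be the solution of $\Box\G F=F$ that vanishes for large $t$. With a constant $c_n>0$,
\begin{equation}\label{fund}
\G F(X)=-c_n\int_{t'>t}\delta^{(n-1)}(q)F(X')\,\D X',\qquad q=(t'-t)^2-|x'-x|^2 .
\end{equation}
On $\C$ it depends only on $F|_\C$. We drop the index $j$ in the next lemma.

\begin{lem}\label{ret}
Let $F\in C^\infty(\C)$ be supported in $\{V\le2v^{1-\ep},\ \frac12\le t\le2\}$. Suppose that $|\p^iF|\le\ell^{-i}$ for $i\le k+n$. Then
\[
|\p^k\G F|\lesssim v^{1-C\ep}\ell^{-k}(v+t)^{-n}\qquad\text{on }\C.
\]
The same holds with $\ell'$ in place of $\ell$.
\end{lem}

\begin{proof}
We may assume $k=0$. Write $v_+=2v^{1-\ep}$. Integrating \eqref{fund} in $t'$ gives
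\[
\G F(X)=\sum_{i=0}^{n-1}c_{n,i}\int|z|^{i+1-2n}(\p_t^iF)(t+|z|,x+z)\,\D z .
\]
The integrand vanishes unless $|z|\le2$, $t\le|x|+v_+$ and $|x|+|z|-|x+z|\le v_+$. For fixed $|z|$, the last condition confines $z/|z|$ to a cap of measure
\[
\lesssim\min\big(1,(v_+/|x|)^n\big)+\min\big(1,(v_+/|z|)^n\big).
\]
The second minimum is at most $(v_+/|z|)^{i+1}$. So the $i$-th term is $O\big(\ell^{-i}v_+^n(v_++t)^{-n}+\ell^{-i}v_+^{i+1}\big)$, which suffices.
\end{proof}

\section{The wave--Klein-Gordon cascade}\label{approx}

\begin{prop}\label{prop:approx}
There are $c>0$ and smooth functions $\psi$ and $u$, defined on $\C$ for small $t$ with values in $\R$ and $\R^\nu$, such that
\begin{equation}\label{close}
|\p^k(\psi-\bar\psi)|\lesssim t^{c-1/4-k}\quad(1\le k\le8),\qquad|\p^ku|\lesssim_k t^{15-5k/4}\quad(k\ge0).
\end{equation}
Every derivative of $\psi$ is bounded by a negative power of $t$, and $\phi_a=\psi\e+u$ solves \eqref{WM} up to a flat error.
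\end{prop}

\subsection{The induction}
We replace each $\bar\psi_j$ by a smooth function $\psi_j$ on $\C$ that satisfies \eqref{H1} and
\begin{equation}\label{H2}
t^{k+1/4}|\p^k(\psi_j-\bar\psi_j)|\le v_j^{1/4}\min(t/\eta_j,\eta_j/t),\qquad1\le k\le8 .
\end{equation}
For $j$ below a large $j_0$ we take $\psi_j=\bar\psi_j$. For $j\ge j_0$, the function $\psi_j$ will vanish for $t\ge2\lambda_j$ and be a free wave for $t\le\lambda_j/2$. The constants $C_k$ in \eqref{H1} are fixed beforehand, as specified in Section \ref{closing}. All implicit constants may depend on them, but not on $j$ or $j_0$.

Suppose that $\psi_i$ is known for $i<j$. We drop the index $j$ from $\lambda,v,h,\ell,\ell',\chi$, rescale by $\lambda$, and work on $\C_1=\C\cap\{\frac12\le t\le2\}$. There
\[
\Psi(X)=h\Big(\psi_{\rm in}+\sum_{i<j}\psi_i\Big)(\lambda X)
\]
is a free wave, and with $c=1/68$,
\begin{equation}\label{Psi}
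|\p^k(\Psi-\bar\psi)|\lesssim\lambda^c\quad(1\le k\le8),\qquad|\p^k\Psi|\lesssim_k\ell^{-(k-7)}\quad(k\ge8).
\end{equation}

For the first bound, sum \eqref{H2} over $i<j$, using that $v_i^{1/4}=\eta_i^c$ and that $(\eta_i)$ is lacunary. By \eqref{H1}, each omitted $\bar\psi_i$ with $i\ge j$ contributes $O(v_i^{n-11})$. For the second bound, \eqref{H1} and $\lambda_i\ell_i'\ge\lambda\ell$ show that $\psi_i$ contributes
\[
O\big(v^{-3/4-9\ep}\ell^{8-k}\min(\lambda/\eta_i,\eta_i/\lambda)\big).
\]
We extend $\Psi$ and $\bar\psi$ across $V=0$.

\subsection{Rays that graze the cone}\label{rays}
Put $p=\D\Psi$ and $\Omega^2=-\M(p,p)$. Split a covector as $\xi=\kappa p+\xi_\perp$ with $\M(p,\xi_\perp)=0$. The phase $S$ of the packet will solve
\begin{equation}\label{eik}
H(X,\D S)=0,\qquad H(X,\xi)=\M(\xi_\perp,\xi_\perp)-\Omega^2E(\kappa).
\end{equation}
Its rays are the integral curves of $Z=\frac12\p_\xi H=\xi_\perp+\frac12E'(\kappa)p$.

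Let $\vartheta(\omega)$ be the spherical distance to one of the two antipodal points near which $\chi$ vanishes. First take $\Psi=\bar\psi$. On $\{t=r=1\}$ we can choose $\xi=\xi_t\D t+\xi_r\D r+\xi_\vartheta\D\vartheta$ with constant coefficients so that
\[
\kappa=\kappa_0,\qquad ZV=0,\qquad H=0 .
\]
Indeed, since $\D V$ is null, the second condition fixes the radial part of $\xi_\perp$, with length $\Omega|E'|/2$. The third then reads $\xi_\vartheta^2=\Omega^2(E-E'^2/4)$, which is positive by \eqref{tach}.

If $p$ were identically $\D t$, the rays would be straight lines with $Zt=-E'/2\ne0$ and $Z^2V=-\xi_\vartheta^2<0$ at these points. Using \eqref{almostlinear}, we fix $\Lambda$ so large that $Zt\neq0$ and $Z^2V<0$ also hold there for $\bar\psi$.

For the actual $\Psi$, solve \eqref{eik} by characteristics, with $S=\xi_rr+\xi_\vartheta\vartheta$ on $t=1$ and $\p_tS$ near $\xi_t$. By \eqref{Psi}, for large $j$ the solution exists in a fixed neighborhood of $\{t=r=1,\ \omega\in\supp\chi\}$. It converges in $C^3$ to the solution for $\bar\psi$ as $j\to\infty$. From now on $\xi=\D S$.

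The hypersurface $\Sigma=\{ZV=0\}$ is transversal to $Z$, and $(V,\omega)$ are coordinates on it. This is clear for $\bar\psi$, where $ZV$ depends only on $(t,r)$, and it persists for large $j$. We label each ray by the coordinates $(V_*,\omega_*)$ of its point on $\Sigma$, and let $\tau$ be the flow parameter measured from that point. In the coordinates $(\tau,V_*,\omega_*)$,
\begin{equation}\label{parab}
V=V_*-b(\omega_*)\tau^2+O(|\tau|^3+|V_*|\tau^2),\qquad\omega=\omega_*+O(|\tau|),\qquad b\approx1 .
\end{equation}
Let $\T$ be the part of $\C_1$ in this chart where $V_*\in[\ell,v^{1-\ep}]$ and $\omega_*\in\supp\chi$. On $\T$ we have $|\tau|\lesssim v^{(1-\ep)/2}$. Thus $\T$ is a union of short ray segments with both ends on $V=0$, and $\kappa\to\kappa_0$ uniformly on $\T$ as $j\to\infty$.

Call a quantity \emph{tame} if its $k$-th derivatives are $O(\ell^{-\max(k-4,0)})$ for all $k$. By \eqref{Psi}, the Hamiltonian vectorfield has tame first derivatives. Differentiating the characteristic equations shows that the same is true of the flow. Hence $p$, $\xi$, $\kappa$, $Z$ and the change of coordinates are tame, together with their first derivatives.

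\subsection{The wave packet}
We look for a solution of the form $\Phi(X,\Psi/h,S/h)$, where
\[
\Phi(X,\sigma,\theta)=\sigma\e+U(X,\sigma,\theta)
\]
and $U$ is periodic in $\sigma$ and $2\pi$-periodic in $\theta$. The symbol $\avg$ denotes the mean in $(\sigma,\theta)$. For such profiles and for functions on $\C_1$, we write $U=\mathcal O(v^m)$ if $|\p_X^k\p_{\sigma,\theta}^{k'}U|\lesssim_{k,k'}v^m\ell^{-k}$ for all $k,k'$.

With $D=\p_X+h^{-1}(p\p_\sigma+\xi\p_\theta)$, equation \eqref{WM} follows from the vanishing of
\[
\mathcal E=h^2\big(D^\alpha D_\alpha\Phi+\Gamma(\Phi)(D^\alpha\Phi,D_\alpha\Phi)\big)=(P_0+hP_1+h^2\Box_X)U+\mathcal N(U,hDU).
\]
By \eqref{fermi} and \eqref{eik}, the linear operators act on the coefficient of $e^{il\theta}$ as
\begin{align*}
P_0&=\Omega^2\big(J_{l\kappa}-l^2E(\kappa)\big),\\
P_1&=2\big(p^\alpha(\p_\sigma+il\kappa)+il\xi_\perp^\alpha\big)\p_\alpha+il\,\Box S .
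\end{align*}
The term $\mathcal N$ is smooth and at least quadratic in $(U,hDU)$. It vanishes when $U$ is parallel to $\e$.

For $l\ne0$, use an analytic orthonormal frame of the range of $\Pi_l$. By \eqref{HF}, in this frame
\begin{equation}\label{transport}
\Pi_lP_1\Pi_l=2il\,Z+\text{a tame matrix}.
\end{equation}
Let $A=\Pi_1A$ solve $\Pi_1P_1A=0$, and let it equal a unit frame vector times $\chi(\omega_*)(w(\omega_*)G_j(V_*))^{1/2}$ on $\Sigma$. The square root of $G_j$ means $\zeta_j(\lambda\,\cdot)G^{1/2}$. The tame function $w\approx1$ is chosen in \eqref{norm} below. Then $A$ is supported in $\T$, and
\begin{equation}\label{amp}
\|A\|^2=\chi(\omega_*)^2G_j(V_*)\,\tilde w,\qquad A=\mathcal O(v^{m_0}),\quad m_0=\tfrac{n-1}2,
\end{equation}
where $\tilde w$ is tame and equals $w$ on $\Sigma$.

\begin{lem}\label{wkb}
For large $j$ there is a real profile $U=(\G F)\e+U^\sharp$, with $F=\mathcal O(1)$ and $U^\sharp$ supported in $\T$ and $\avg\langle U^\sharp,\e\rangle=0$, such that
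\[
U=\sqrt2\re(Ae^{i\theta})+\mathcal O(v^{m_0+3/2}),\qquad\mathcal E=\mathcal O(v^m)\ \text{ for every }m .
\]
\end{lem}

\begin{proof}
Write $P_0^{-1}$ for the inverse of $P_0$ on the orthogonal complement of its kernel. By Lemma \ref{bloch}, for each fixed $l$ and large $j$ it depends smoothly on $\kappa$ throughout $\T$. Note that $h/\ell^2\le v^{3/2}$. The first approximation
\[
U=\sqrt2\re\big((A-hP_0^{-1}P_1A)e^{i\theta}\big)
\]
therefore has $\mathcal E=\mathcal O(hv^{m_0+3/2})$.

Suppose that $U=\mathcal O(v^{m_0})$ has the stated form and that $\mathcal E=\mathcal O(v^m)$. The error is supported in $\T$, since outside $\T$ the profile is a free wave times $\e$. By Taylor expanding $\mathcal N$, we write $\mathcal E$ as a finite sum $\sum\mathcal E_le^{il\theta}$ supported in $\T$, plus $\mathcal O(v^{m+3/2})$. We correct each harmonic.
\begin{itemize}
\item For $l\ne0$, use \eqref{transport} to solve $\Pi_lP_1A_l=-\Pi_l\mathcal E_l$ with $A_l=\Pi_lA_l$ and $A_l|_\Sigma=0$. Add
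\[
h^{-1}A_l-P_0^{-1}(\mathcal E_l+P_1A_l)
\]
to the $l$-th harmonic of $U$. This is $\mathcal O(h^{-1}v^m)$ and is supported in $\T$. It leaves a linear error $\mathcal O(v^mh/\ell^2)$.
\item For $l=0$, put $a=\avg\langle\mathcal E_0,\e\rangle$ and add
\[
-h^{-2}(\G a)\e-P_0^{-1}(\mathcal E_0-a\e).
\]
This makes sense because $\ker J_0=\mathbb C\e$, and it is $\mathcal O(h^{-2}v^m)$ by Lemma \ref{ret}. It leaves a linear error $\mathcal O(v^mh/\ell)$.
\end{itemize}
The change in $\mathcal N$ is $\mathcal O(v^{m_0+m-8})$. So the new error is $\mathcal O(v^{m+3/2})$. The zeroth harmonic of the error originates in $\mathcal N$ and is $\mathcal O(v^{2m_0})$ at every step. Hence all corrections are $\mathcal O(v^{m_0+3/2})$, and their orders tend to infinity.

The constants at the $N$-th step, and the required size of $j$, depend only on $N$. Stop after $N(j)$ steps. Here $N(j)\to\infty$ so slowly that these steps are all defined, and their constants for derivatives of order at most $N(j)$ are at most $v^{-1}$. This gives the lemma.
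\end{proof}

\subsection{The emitted pulse}

\begin{lem}\label{source}
Put $\Xi=Ep+\frac12E'\xi_\perp-\kappa Z$ and $F_0=-h^{-1}\dv(\|A\|^2\Xi)$. Then
\[
F=F_0+\mathcal O(h^{-1}v^{n-1/2-\ep}),\qquad |F|\lesssim h^{-1}v^{n-7/4-C\ep}.
\]
\end{lem}

\begin{proof}
Since $D$ commutes with $\p_\sigma$,
\[
h^{-2}g(\mathcal E,\p_\sigma\Phi)=D^\alpha g(D_\alpha\Phi,\p_\sigma\Phi)-\tfrac12\p_\sigma g(D^\alpha\Phi,D_\alpha\Phi).
\]
Averaging shows that $\dv\avg g(D\Phi,\p_\sigma\Phi)=\mathcal O(v^m)$ for every $m$. By \eqref{fermi},
\[
h\avg g(D\Phi,\p_\sigma\Phi)=p+h\,\D\G F+\avg\big(\langle hDU,\p_\sigma U\rangle-p\langle\Rm U,U\rangle\big)+\mathcal O(v^{3m_0}).
\]
Write $A'=(\p_\sigma+i\kappa)A$. The eigenvalue equation and \eqref{HF} give
\[
\|A'\|^2-\avg\langle\Rm A,A\rangle=E\|A\|^2,\qquad\re\avg\langle A',iA\rangle=\tfrac12E'\|A\|^2 .
\]
Up to $\mathcal O(v^{2m_0+3/2})$, the quadratic mean above is therefore
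\[
\re\avg\langle pA'+i\xi_\perp A,\ A'-i\kappa A\rangle-p\avg\langle\Rm A,A\rangle=\|A\|^2\Xi .
\]
Take the divergence and use $\dv p=0$. The bound on $F$ follows from \eqref{amp} and \eqref{abel}.
\end{proof}

On $\Sigma$ we have $ZV=0$, and so
\[
\Xi V=(E-E'^2/4)\,\M(p,\D V)<0 ,
\]
uniformly in $j$. Write $\D X=\mathsf j\,\D\tau\,\D V_*\,\D\omega_*$. We define $w(\omega_*)>0$ by requiring
\begin{equation}\label{norm}
c_n\,w\,\mathsf j\,(2r)^{-n}\,b^{-1/2}\,|\Xi V|=1\qquad\text{at }\tau=V_*=0 .
\end{equation}

\begin{lem}\label{emit}
For $X\in\C$ with $t\le v^{0.99}$ and $0\le k\le8$,
\[
\big|\p_X^k\big(\G F(X)-\bar\psi_j(\lambda X)\big)\big|\lesssim v^{0.4}\,h^{-1}v^{-1/4-k}.
\]
\end{lem}

\begin{proof}
By Lemmas \ref{ret} and \ref{source}, we may replace $F$ by $F_0$. Continue $A$ a short distance along the rays beyond $\C$. Integrating by parts in \eqref{fund},
\[
\G F_0(X)=-c_nh^{-1}\int\delta^{(n)}(q)\,(\Xi q)\,\tilde w\,\mathsf j\,\chi(\omega_*)^2G_j(V_*)\,\D V_*\,\D\tau\,\D\omega_*,
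\]
where $(\tau,V_*,\omega_*)$ are the coordinates of $X'$ and $\Xi$ acts on $X'$. The integrand is supported in $\T$. There
\[
q=(t'+r')\big(V(X')-t+x\cdot\omega'\big)+O(v^{1-\ep}t+t^2).
\]
By \eqref{parab}, the zero of $q$ in the variable $V_*$ is
\[
V_*=t-x\cdot\omega_*+b\tau^2+O(v^{1.48}).
\]
Let $r_*$ be the value of $r$ at $(0,0,\omega_*)$. Up to errors $O(v^{0.48})$ we have
\[
\p_{V_*}q=2r_*,\qquad\p_Xq=2r_*(-1,\omega_*),\qquad\Xi q=2r_*\Xi V,
\]
and $\Xi V$, $\tilde w$, $\mathsf j$ equal their values at $(0,0,\omega_*)$.

Differentiate $k$ times in $X$ and carry out the integral in $V_*$. The term in which $n+k$ derivatives fall on $G_j$ is $O(v^{-3/4-k-C\ep})$. By tameness, the bounds for all other terms gain a factor $\ell$. In the main term we make the replacements listed above, with an error $O(v^{0.48-3/4-k-C\ep})$. The range of $\tau$ has length $O(v^{(1-\ep)/2})$. So, up to the claimed error and with its derivatives, $\G F_0$ equals
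\[
(-1)^nc_nh^{-1}\iint w\,\mathsf j\,(2r_*)^{-n}|\Xi V|\,\chi^2\,G_j^{(n)}(t-x\cdot\omega_*+b\tau^2)\,\D\tau\,\D\omega_* .
\]
The $\tau$-integral of $G_j^{(n)}$ is $b^{-1/2}\A G_j^{(n)}(t-x\cdot\omega_*)$. Since $n$ is odd, \eqref{norm} turns the expression into \eqref{pulse}.
\end{proof}

\subsection{Closing the induction}\label{closing}
The construction loses derivatives, so we smooth $F$. Extend it across $V=0$. Convolve it at scale $\ell'$ with a fixed Schwartz function whose Fourier transform is $1$ near the origin. Then multiply by a standard cutoff that equals $1$ on $\T$ and is supported in $\{|V|\le2v^{1-\ep},\ \frac12<t<2\}$. Call the result $\tilde F$.

Since $\ell'/\ell$ is a positive power of $v$, we have $\tilde F-F=\mathcal O(v^m)$ on $\C_1$ for every $m$. Moreover $|\p^k\tilde F|\lesssim_k(\ell')^{-k}\sup|F|$ with universal constants. Define
\[
\psi_j(\lambda X)=\G\tilde F(X).
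\]
Lemmas \ref{ret} and \ref{source} give
\[
|\p^k\G\tilde F|\le C_k'\,K\,h^{-1}v^{-3/4-C\ep}(\ell')^{-k}(1+t/v)^{-n},
\]
where the $C_k'$ are universal and $K$ does not depend on $k$ or $j$. We fix $C_k\ge C_k'$ at the outset. Then \eqref{H1} holds as soon as $Kv^{1/4-C\ep}\le1$, which is true for large $j_0$.

We check \eqref{H2} in the rescaled variables. For $t\le v^{0.99}$, Lemma \ref{emit} bounds its left side by a constant times
\[
v^{0.4}(t/v)^{k+1/4}\le v^{0.3}\min(t/v,v/t).
\]
For $t\ge v^{0.99}$, apply \eqref{H1} to $\psi_j$ and $\bar\psi_j$ separately. This gives the bound $v^{-1}(v/t)^{n-9}\le v\cdot v/t$. Thus \eqref{H2} holds for large $j_0$, and the induction closes.

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Put $\psi=\psi_{\rm in}+\sum_j\psi_j$. The sum is locally finite on $\C$. The bounds on $\psi$ follow from \eqref{H1} and \eqref{H2}.

For $j\ge j_0$ and $X\in\C_1$, put $u(\lambda_jX)=U^\sharp(X,\Psi/h,S/h)$, using the objects of the $j$-th step. Put $u=0$ elsewhere. Each derivative costs $(\lambda h)^{-1}=\lambda^{-5/4}$, and $v^{m_0}\le\lambda^{15}$. This proves \eqref{close}.

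On the $j$-th slab, $\phi_a$ equals $\Phi(X,\Psi/h,S/h)+\G(\tilde F-F)\e$. By Lemma \ref{wkb}, the error in \eqref{WM} and all its derivatives are $O(\lambda_j^m)$ for every $m$. Between the slabs, $\phi_a$ is a free wave times $\e$, which is an exact solution.
\end{proof}

\section{The linearized problem}\label{lin}

Extend $\bar\psi$, $\rho$, $\psi$, $u$ and the flat error $\mathfrak f$ of Proposition \ref{prop:approx} across $V=0$. By \eqref{fermi} and \eqref{close}, the linearization of \eqref{WM} at $\phi_a$ is $\PP+\mathcal B$, where
\[
\PP=\Box-\Omega^2\Rm(\psi),\qquad\Omega^2=-\M(\D\psi,\D\psi),
\]
and $\mathcal B$ is a first order operator whose coefficients are $O(t^{11})$ in $C^1$. We cut off $\mathfrak f$ and all lower order coefficients in the region $\frac32t\le r\le2t$, so that they are defined for all $x$. We work on
\[
\C^+=\{0<t<t_0,\ r<t+t^2\},
\]
where $\Omega\approx t^{-5/4}$. Constants are uniform for small $t_0$, and $o(1)$ refers to the limit $t_0\to0$.

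\subsection{A weighted Morawetz estimate}
Choose a smooth function $N$ with $0\le N(s)\le|\log s|^{1/2}$, such that $N(s)\to\infty$ as $s\to0$ and $(s\p_s)^kN$ is bounded for each $k\ge1$. Set
\[
W_0(s)=\exp\Big(-\int_s^{1/2}N(s')\frac{\D s'}{s'}\Big),\qquad\varpi(t)^2=t\,W_0(t^\beta).
\]
Then $\varpi=O(t^m)$ for every $m$. We let $N$ diverge so slowly that every derivative of $\mathfrak f$ is $O(\varpi)$. Finally, put
\[
W=W_0(\varrho),\qquad\varrho^2=\rho^2+t^{2\beta}|\log t|^{-2}.
\]
On $\C^+$ we have $|\log t|^{-1}\le\varrho/t^\beta\lesssim1$. Therefore
\begin{equation}\label{W}
\varpi^2\lesssim W\lesssim t^{-2}\varpi^2,\qquad|\p^kW|\lesssim\big(t^{-1}|\log t|^2\big)^kW\quad(k\le3).
\end{equation}
Note that $t^{-1}|\log t|^m=o(\Omega)$ for every $m$.

\begin{prop}\label{mor}
For small $t_0$, every $z\in C_c^\infty(\C^+;\R^\nu)$ orthogonal to $\e$ satisfies
\[
I:=\int W\big(|\p z|^2+\Omega^2|z|^2\big)\lesssim\int W|\PP z|^2 .
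\]
\end{prop}

\begin{proof}
Let $T=-\Omega^{-2}\nabla\psi$, so that $T\psi=1$ and $|T|\lesssim\Omega^{-1}$. The form $\mathsf h^{\alpha\alpha'}=\M^{\alpha\alpha'}+\Omega^2T^\alpha T^{\alpha'}$ is nonnegative and annihilates $\D\psi$. Write
\[
|\nabla^\perp z|^2=\mathsf h^{\alpha\alpha'}\langle\p_\alpha z,\p_{\alpha'}z\rangle,\qquad\mathcal R=I^{1/2}\|W^{1/2}\PP z\|_{L^2}+o(1)I .
\]
It suffices to prove $I\lesssim\mathcal R$.

\emph{Step 1: derivatives along the level sets of $\psi$.} Let $Y=\bar Y-(\bar Y\psi/\psi_t)\p_t$, so that $Y\psi=0$. Put $Q=\frac12\dv(WY)+WY\log\Omega$. Since $Y$ annihilates $\Rm(\psi)$, integration by parts gives
\begin{equation}\label{id}
\begin{gathered}
-\int\langle\PP z,WYz+Qz\rangle=\int\pi_{\alpha\alpha'}\langle\p^\alpha z,\p^{\alpha'}z\rangle-\frac12\int(\Box Q)|z|^2,\\
\pi=\tfrac12\Omega^{-2}\mathcal L_{WY}(\Omega^2\M).
\end{gathered}
\end{equation}
The terms containing $\Rm$ cancel by the choice of $Q$. By \eqref{close} and \eqref{W}, $|\Box Q|=o(1)W\Omega^2$.

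Replacing $Y$ and $\psi$ by $\bar Y$ and $\bar\psi$ changes $\pi/W$ by $O(t^c|\log t|^2)$. The error from working in $\C^+$ rather than $\C$ is no larger. We also have
\[
\D\log W=N\varrho^{-2}\big(\rho\,\D\rho+O(t^{2\beta-1}|\log t|^{-2})\,\D t\big).
\]
Since $|\bar Y|\approx r\approx\rho t^{1-\beta}$, the $\D t$ term contributes $O(N/|\log t|)=o(1)$ to $\pi/W$. If $\hat\rho$ denotes the unit covector along $\D\rho$, we obtain
\[
\pi/W=\bar\pi+N\rho^2\varrho^{-2}\,\hat\rho\otimes\hat\rho+o(1).
\]
By Lemma \ref{convex}, the radial entry of $\bar\pi$ is at least $\frac12$ when $r/t$ is below a fixed constant. Elsewhere it is bounded, while $N\rho^2\varrho^{-2}\to\infty$. The angular entries are bounded below. Thus \eqref{id} yields
\begin{equation}\label{perp}
\int W|\nabla^\perp z|^2\lesssim\mathcal R .
\end{equation}

\emph{Step 2: the remaining terms.} With $\Delta^\perp=\p_\alpha\mathsf h^{\alpha\alpha'}\p_{\alpha'}$,
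\[
\Omega^2(T^2z+\Rm z)=\Delta^\perp z-\PP z+O(t^{-1}|\p z|).
\]
Put $y=(z,Tz)$, and evaluate the matrix of Lemma \ref{lyap} at $\psi$. In block notation,
\[
T\langle\Q y,y\rangle\ge|y|^2+2\langle\Q_{21}z+\Q_{22}Tz,\ T^2z+\Rm z\rangle .
\]
Multiply by $W\Omega^2$ and integrate. The left side contributes $o(1)I$, because $\dv(W\Omega^2T)=o(1)W\Omega^2$.

In the term with $\Delta^\perp z$ we integrate by parts. No derivative falls on $\Q(\psi)$, since $\mathsf h$ annihilates $\D\psi$. Derivatives falling on $W$ or $T$ give $o(1)I$. What remains is
\[
-2\int W\mathsf h^{\alpha\alpha'}\langle\Q_{21}\p_\alpha z+\Q_{22}T\p_\alpha z,\p_{\alpha'}z\rangle
=\int W\mathsf h^{\alpha\alpha'}\langle(\Q_{22}'-2\Q_{21})\p_\alpha z,\p_{\alpha'}z\rangle+o(1)I .
\]
Here we used the symmetry of $\Q_{22}$ to integrate by parts along $T$. By \eqref{perp}, we conclude that $\int W\Omega^2|y|^2\lesssim\mathcal R$. Since $|\p z|\lesssim\Omega|Tz|+|\nabla^\perp z|$, this proves $I\lesssim\mathcal R$.
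\end{proof}

\subsection{A right inverse}
For functions on $(0,t_0)\times\R^d$, define
\[
\|F\|_{s,a}=\|t^a\varpi^{-1}F\|_{L^2_tH^s_x},\qquad[w]_{s,a}=\|w\|_{s+1,a}+\|\p_tw\|_{s,a}.
\]
Let $\mathcal D$ be the Duhamel operator for $\Box$ with zero data at $t=0$. The function $t^{-a}\varpi$ is increasing near $0$, so $[\mathcal DF]_{s,a}\lesssim\|F\|_{s,a}$.

If $[w]_{s,a}$ and $\|\Box w\|_{s,a}$ are finite, the Cauchy data of $w$ tend to zero as $t\to0$, and so $w=\mathcal D\Box w$. For such $w$, Gronwall's inequality gives
\begin{equation}\label{energy}
\sup_t\,t^a\varpi^{-1}\|(w,\p w)(t)\|_{H^s}\lesssim_a\|(\Box+b^\alpha\p_\alpha)w\|_{s,a}.
\end{equation}
This holds for $s=0$ if the matrices $b^\alpha$ are bounded, and for $s=-1$ if they are bounded in $C^1_x$.

\begin{prop}\label{inverse}
For small $t_0$ there are linear maps $F\mapsto w$ and $F\mapsto F_{\rm out}$, defined when $\|F\|_{-1,0}<\infty$, such that
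\[
(\PP+\mathcal B)w=F+F_{\rm out},\qquad F_{\rm out}=0\ \text{ on }\C .
\]
For each integer $s\ge0$ there is $a_s$ such that
\[
\|F_{\rm out}\|_{s,a_s}\lesssim\|F\|_{-1,0},\qquad\|(w,\p w)(t)\|_{H^s}\lesssim t^{-a_s}\varpi(t)\|F\|_{s,0}.
\]
\end{prop}

\begin{proof}
Let $\|F\|_{-1,0}=1$.

\emph{Step 1: a rough solution.} For normal test functions $z$ on $\C^+$, Proposition \ref{mor} and \eqref{W} give
\[
\Big|\int\langle F,z\rangle\Big|\lesssim\|t^{-1}\varpi\PP z\|_{L^2}.
\]
The operator $\PP$ is formally symmetric, so the Riesz representation theorem solves the normal part of $\PP w_0=F$ on $\C^+$, linearly in $F$. On the tangential part $\PP=\Box$, and we use $\mathcal D$. Extending $w_0$ by zero, we have $\|w_0\|_{0,1}\lesssim1$.

Take cutoffs $\varphi_1,\varphi_2$ supported in $\{r<t+t^2\}$, with $k$-th derivatives $O(t^{-2k})$. Let $\varphi_1=1$ for $r\le t+t^2/2$, and let $\varphi_2=1$ near $\supp\varphi_1$. The function $y=\varphi_2w_0$ satisfies $\p_t^2y=y_1+\p_ty_2$ with $\|y_1\|_{-2,5}+\|y_2\|_{0,3}\lesssim1$.

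Take the Fourier transform in $x$. At frequency $k$, average $\p_t\hat y-\hat y_2$ over time intervals of length comparable to $\min(t,\langle k\rangle^{-1})$. Since its time derivative is $\hat y_1$, this gives $\|\p_ty\|_{-1,5}\lesssim1$. It follows that
\[
\PP(\varphi_1w_0)=F+F_1,\qquad[\varphi_1w_0]_{-1,10}+\|F_1\|_{-1,10}\lesssim1,
\]
where $F_1=(\varphi_1-1)F+[\Box,\varphi_1]y$ is supported in $r\ge t+t^2/2$.

\emph{Step 2: smoothing the exterior source.} Let $F_{\rm out}(t)$ be the spatial mollification of $F_1(t)$ at scale $t^{20}$, with a compactly supported kernel. It vanishes on $\C$ and obeys the stated bounds. The remainder $F_2=F_1-F_{\rm out}$ satisfies
\[
\|F_2\|_{-1,10}+\|F_2\|_{-2,-10}\lesssim1 .
\]
Set $w=\varphi_1w_0-\mathcal DF_2$. Then $[w]_{-1,10}\lesssim1$ and
\[
(\PP+\mathcal B)w=F+F_{\rm out}+\big(\Omega^2\Rm\,\mathcal DF_2+\mathcal Bw\big).
\]
In $C^1$, the coefficient $\Omega^2\Rm(\psi)$ is $O(t^{-4})$ and those of $\mathcal B$ are $O(t^{11})$. Since $\|\mathcal DF_2\|_{-1,-10}\lesssim1$, the last bracket is $O(t_0)$ in the norm $\|\cdot\|_{-1,0}$. A Neumann series removes it.

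\emph{Step 3: regularity.} We use induction on $s\ge0$, starting from the bound on $[w]_{-1,10}$. Apply \eqref{energy} in $H^{-1}$ to spatial difference quotients of $\p_x^sw$, taking $b^\alpha\p_\alpha$ to be the first order part of $\mathcal B$. The commutators and the zeroth order terms are bounded by $\|(w,\p w)\|_{H^{s-1}}$ times a negative power of $t$. The source is controlled by $\|F\|_{s,0}$ and the bounds on $F_{\rm out}$. This gives the estimate in $H^s$ after increasing $a_s$.
\end{proof}

\section{Finite time blow-up}\label{final}

\begin{thm}\label{main}
Let $\gamma$ be a hyperbolic closed geodesic in $(M,g)$, and let $d=999$. There are $t_0>0$ and a smooth wave map
\[
\phi:\{(t,x):0<t<t_0,\ |x|\le t\}\to M
\]
such that, uniformly in $|x|\le t$,
\[
\operatorname{dist}\big(\phi(t,x),\gamma(\psi(t,x))\big)\lesssim t^{15},\qquad|\p_t\phi(t,x)|_g\approx t^{-5/4}.
\]
Here $\psi$ is the function from Proposition \ref{prop:approx}.
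\end{thm}

\begin{proof}
For $\phi=\phi_a+w$, equation \eqref{WM} on $\C$ reads
\[
(\PP+\mathcal B)w=-\mathfrak f-\mathcal M(X,w,\p w).
\]
The remainder $\mathcal M$ is smooth and at least quadratic in $(w,\p w)$. For small $(w,\p w)$, each of its derivatives is bounded by a negative power of $t$. We cut it off in $\frac32t\le r\le2t$ as before.

Fix an integer $s>d/2+1$, and let $w=w(F)$ be given by Proposition \ref{inverse}. For $F,F'$ in the unit ball of $\|\cdot\|_{s,0}$, the algebra property of $H^s$ gives, for some $a$,
\[
\|\mathcal M(w(F))-\mathcal M(w(F'))\|_{s,0}\lesssim\Big(\sup_{t<t_0}t^{-a}\varpi(t)\Big)\|F-F'\|_{s,0}.
\]
Both this supremum and $\|\mathfrak f\|_{s,0}$ tend to zero with $t_0$. Hence $F\mapsto-\mathfrak f-\mathcal M(w(F))$ is a contraction of the unit ball. Its fixed point gives
\begin{equation}\label{eqw}
(\PP+\mathcal B)w+\mathcal M(X,w,\p w)=-\mathfrak f+F_{\rm out},\qquad\|(w,\p w)(t)\|_{H^s}\lesssim t^{-a_s}\varpi .
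\end{equation}

The same bound holds for all larger $s$, with larger $a_s$ and the same $t_0$. To pass from $s$ to $s+1$, apply $\p_x^s$ and one spatial difference quotient to \eqref{eqw}. The top order terms have the form $b^\alpha\p_\alpha$ with bounded $b^\alpha$. Since $s>d/2+1$, the other terms involving $w$ are $O(t^{-a}\varpi)$ in $L^2_x$ for some $a$. The right side of \eqref{eqw} is controlled in every Sobolev norm. So \eqref{energy} in $L^2$ gives the bound in $H^{s+1}$.

On $\C$ we have $F_{\rm out}=0$, and the equation then gives all time derivatives. Thus $\phi$ is a smooth wave map up to the boundary $|x|=t$. The estimates follow from \eqref{close} and \eqref{eqw}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rough}]
Let $d\ge999$. Regard the map of Theorem \ref{main} as a function on $\{|x|\le t\}\subset\R^{1+d}$ that is independent of the additional variables. Fix $t_1<t_0$.

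The data $(\phi,-\p_t\phi)(t_1,\cdot)$ are smooth on the closed ball $|x|\le t_1$, and $\phi$ takes values in the convex coordinate domain $\R\times B$. Extend them smoothly to $\R^d$, with constant position and zero velocity outside a larger ball, and map them to $M$. By uniqueness in light cones \cite{SS}, a global smooth solution with these data at time $0$ would equal $\phi(t_1-t,x)$ for $0\le t<t_1$ and $|x|\le t_1-t$. Its time derivative at $x=0$ would be unbounded as $t\uparrow t_1$, which is a contradiction.
\end{proof}

\end{document}
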